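\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\ind}{{\rm ind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\begin{document}

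\title{Unstable Gerstner waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gerstner's trochoidal wave is an explicit traveling periodic solution of the water wave problem in infinite depth, parametrized by its steepness $\eps\in(0,1)$. Its instability has been known only for $\eps>1/3$, and only under three-dimensional perturbations of vanishing wavelength. We prove that it is spectrally unstable at every steepness, already under two-dimensional perturbations. The unstable spectrum is unbounded. It includes infinitely many closed curves accumulating at each point of a divergent sequence on the imaginary axis, and we determine their shape and size to leading order.

The instability comes from resonances between a short surface wave and the vortical modes of the fluid beneath it. Following Hur and Yang, we apply the Weierstrass preparation theorem to an Evans function and then to the resulting discriminant, which leaves a single index. We compute the index as the order of the resonance tends to infinity, with the steepness fixed, and find it positive. The proof requires neither small amplitude nor numerical computation.
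\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

We study gravity waves on a two-dimensional body of water of infinite depth. The water is inviscid, incompressible and of unit density, and it may carry vorticity. Let $x$ be the horizontal coordinate and $y$ the upward vertical coordinate, and let $y=\eta(x,t)$ be the free surface. In a frame moving to the right at the speed $c$, the velocity $\bv=(v_1,v_2)$ and the pressure $P$ obey
\begin{equation}\label{eqn:ww}
\begin{aligned}
&\bv_t+(\bv\cdot\nabla)\bv+\nabla P=(0,-g),\quad \nabla\cdot\bv=0&&\text{for $y<\eta(x,t)$},\\
&\eta_t+v_1\eta_x=v_2,\quad P=0&&\text{at $y=\eta(x,t)$},\\
&\bv\to(-c,0)&&\text{as $y\to-\infty$},
\end{aligned}
\end{equation}
where $g>0$ is the acceleration of gravity.

In 1802, Gerstner \cite{Gerstner} found a family of steady periodic solutions to \eqref{eqn:ww} in closed form, later rediscovered by Rankine \cite{Rankine}. See \cite{Constantin,Henry} for rigorous treatments. The surface is a trochoid. In the frame at rest, every particle travels around a circle, and all particles have the same period. Up to scaling, the family has one parameter, the \emph{steepness} $\eps\in(0,1)$, which is the wave number times the radius of the orbits at the surface.

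The main result on the stability of these waves is due to Leblanc \cite{Leblanc}. Using the short-wavelength method of \cite{FV,LH}, he showed that they are unstable to three-dimensional perturbations when $\eps>1/3$. That method has since been applied to many geophysical relatives of Gerstner's wave. See, for instance, \cite{CG,IK} and the recent \cite{Puntini1,Puntini2}. It detects no exponential growth for Gerstner's wave when $\eps\leq1/3$, and none at any steepness for two-dimensional perturbations. Weakly nonlinear theory does not point to an instability either, because the cubic coefficient of the nonlinear Schr\"odinger equation vanishes for Gerstner's vorticity \cite{AP}. Surface waves riding on a Gerstner wave were studied formally in \cite{NM} and numerically in \cite{ZBB}.

Much more is known about Stokes waves of small amplitude. Their modulational instability was proved in \cite{BM,NS}. Closed curves of unstable spectrum away from the origin, called isolas, were found rigorously in \cite{HY1,BMV,BCMV}, and in \cite{HY2} in the presence of surface tension. Constant vorticity is treated in \cite{HHY1,HHY2}, and waves on an unstable shear flow in \cite{HL}. All these works perturb from a flat surface.

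To the best of our knowledge, it has remained open whether any Gerstner wave with $\eps\leq1/3$ is unstable, and whether any Gerstner wave at all is unstable as a solution to \eqref{eqn:ww}. We show that all of them are.

The method comes from the work of Hur and Yang \cite{HY2} on capillary-gravity waves. Near a collision of two eigenvalues, they replace the periodic Evans function by a quadratic Weierstrass polynomial in the spectral parameter. They then replace the discriminant of that polynomial by a quadratic Weierstrass polynomial in the Floquet exponent. The sign of the second discriminant decides stability. In \cite{HY2} the two colliding modes interact weakly because the amplitude is small. Here the amplitude is arbitrary, and we look for collisions at which the interaction is weak because the resonance is of high order.

\subsection*{Overview of the analysis}

Two properties of Gerstner's wave, recalled in Section \ref{sec:Gerstner}, simplify the linearized problem: all particles have the same period, and the pressure is constant along each streamline. In Section \ref{sec:spec}, we use them to write the problem for the stream function of the perturbation as a tridiagonal system of ordinary differential equations for its harmonics along the streamlines.

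A particle sees the $n$-th harmonic oscillate at a frequency $n+\nu$, where $\nu$ is the spectral parameter and the unit is the orbital frequency. When $\nu=0$, the zeroth harmonic pushes particles steadily across the streamlines, and it does so at all depths at once. Since the vorticity varies with depth, there are infinitely many \emph{vortical modes}, whose frequencies accumulate at $\nu=0$. A short surface wave, concentrated in the $N$-th harmonic, resonates with them when its frequency is close to the integer $N$.

In Section \ref{sec:resonances}, we locate these resonances for large $N$. The central step is to show that the surface wave does force the zeroth harmonic. The forcing is exponentially small in $N$, so it cannot be seen in an expansion in powers of $1/N$. We obtain it from an exact summation formula, combined with estimates at the sharp exponential rate. Its value at the surface is $-4N^5\eps^N(1+O(N^{-1}))$ for each fixed $\eps\in(0,1)$.

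In Section \ref{sec:Evans}, we reduce the spectral problem near the collision with the $j$-th vortical mode to a $2\times2$ determinant. It takes the place of the periodic Evans function of \cite{HY1,HY2}, whose construction requires finite depth. In rescaled variables $\zeta$ for the spectral parameter and $\gamma$ for the Floquet exponent, it converges as $j\to\infty$ to
\[
\zeta(\zeta-\gamma)+\ind(\eps,N)\,\pi\zeta\cot(\pi\zeta),
\]
where $\ind(\eps,N)$ is small and positive. The two preparations are carried out in Section \ref{sec:instability}.

\subsection*{Summary of the main results}

Choose units in which $g=c=1$ and the wavelength is $2\pi$. Theorem \ref{thm:main} asserts that \emph{Gerstner's wave is spectrally unstable to two-dimensional perturbations for every $\eps\in(0,1)$}. More precisely, there are real numbers
\[
\kappa_N=N^2-\frac{1+\eps^2}{1-\eps^2}N+O(N^{-1})
\]
such that, for at least one of any two consecutive large integers $N$, a sequence of isolas converges to $i\kappa_N$. By Corollary \ref{cor:ellipse}, the $j$-th isola is an ellipse to leading order when $j$ is large, and the greatest growth rate on it is
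\[
\frac{4\ell^{5/2}}{\pi^3(\sinh\ell)^{3/2}}\,\frac{N^{11/2}\eps^N}{j^3}\,(1+O(N^{-1})),
\qquad \ell=\log\frac{1+\eps}{1-\eps}.
\]
Corollary \ref{cor:packets} provides exponentially growing perturbations that are periodic, and others that have finite energy.

These growth rates are small, and we do not claim that they are the largest ones. The results concern the linearized equations, and the cusped wave $\eps=1$ is not treated.

\section{Gerstner waves}\label{sec:Gerstner}

Let $g=c=1$ and fix $\eps\in(0,1)$. We identify $\R^2$ with $\C$ and set
\begin{equation}\label{def:Z}
x+iy=Z(s,b)=s+ib+ire^{is},\quad\text{where}\quad r=\eps e^b,\quad s\in\R,\quad b\leq0.
\end{equation}
Then $Z_s=1-re^{is}$ and $Z_b=i(1+re^{is})$, and the Jacobian is $J=1-r^2$. The map $Z$ differs from the identity by a contraction. It is a diffeomorphism onto the region beneath the trochoid $b=0$, and we use $(s,b)$ as coordinates there. Gerstner's wave has the velocity and the stream function
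\[
\bU=-Z_s\quad\text{and}\quad \Psi=-b+\tfrac12(r^2-\eps^2).
\]

\begin{notation*}
A prime, or $\partial$, denotes differentiation in $b$. Unmarked integrals are over $-\infty<b<0$, and $\|\cdot\|$, $L^2$, $H^1$ and $H^1_0$ refer to this half-line. We put
\[
\Omega=\frac{2r^2}{1-r^2}\quad\text{and}\quad S=\frac{2r}{1-r^2},\quad\text{so that}\quad \Omega'=S^2=(1+\Omega)^2-1.
\]
Their values at $b=0$ are $\Omega_0$ and $S_0$. Finally, $\mu=1+\Omega_0$ and $\ell=\log\frac{1+\eps}{1-\eps}$, so that $\mu=\cosh\ell$ and $S_0=\sinh\ell$.
\end{notation*}

\begin{lemma}[The steady flow]\label{lem:steady}
The velocity $\bU$ and the pressure $P=\Psi$ solve \eqref{eqn:ww}. Moreover,
\[
\bU=(\Psi_y,-\Psi_x),\quad \bU\cdot\nabla=-\partial_s,\quad\text{and}\quad \operatorname{curl}\bU=\Omega.
\]
For any function $\psi$,
\begin{equation}\label{eqn:Laplace}
J\Delta\psi=\partial_s\big((1+\Omega+S\cos s)\psi_s+S\sin s\,\psi_b\big)+\partial_b(\mathcal N\psi),
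\end{equation}
where
\[
\mathcal N\psi:=(\psi_y,-\psi_x)\cdot Z_s=S\sin s\,\psi_s+(1+\Omega-S\cos s)\psi_b.
\]
\end{lemma}

\begin{proof}
Since $\nabla b=iZ_s/J$ and $\Psi'=-J$, we have $\nabla\Psi=-iZ_s=i\bU$. This means that $\bU=(\Psi_y,-\Psi_x)$. By definition $\bU\cdot\nabla=-\partial_s$, and hence $(\bU\cdot\nabla)\bU=Z_{ss}=-\nabla\Psi-i$. The curve $b=0$ is a streamline on which $\Psi=0$, so \eqref{eqn:ww} holds. The formulae for $\Delta$ and $\mathcal N$ follow from
\[
|Z_s|^2=J(1+\Omega-S\cos s),\quad |Z_b|^2=J(1+\Omega+S\cos s),\quad Z_s\cdot Z_b=-JS\sin s.
\]
Applied to $\Psi$, they give $J\Delta\Psi=-2r^2$, that is, $\operatorname{curl}\bU=\Omega$.
\end{proof}

\section{Formulation of the spectral stability problem}\label{sec:spec}

\subsection{Linearized equations}

We perturb the velocity and the pressure to $\bU+e^{\lambda t}\bu$ and $\Psi+e^{\lambda t}p$. We describe the perturbed surface as the zero set of $\Psi+e^{\lambda t}m$, so that its vertical displacement is $-e^{\lambda t}m/\Psi_y$ to first order. Discarding quadratic terms in \eqref{eqn:ww} gives
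\begin{equation}\label{eqn:spec}
\begin{aligned}
&\lambda\bu+(\bU\cdot\nabla)\bu+(\bu\cdot\nabla)\bU+\nabla p=0,\quad\nabla\cdot\bu=0&&\text{for $b<0$},\\
&(\lambda-\partial_s)m+\bu\cdot\nabla\Psi=0,\quad p=m&&\text{at $b=0$}.
\end{aligned}
\end{equation}

\begin{definition}[Spectral instability]\label{def:instability}
We call $\lambda\in\C$ an \emph{eigenvalue with Floquet exponent} $\kappa\in\R$ if \eqref{eqn:spec} has a solution with $\bu\neq0$ such that $e^{-i\kappa s}(\bu,p)$ is $2\pi$-periodic in $s$ and, together with all its derivatives, square integrable over one period of the fluid. The wave is \emph{spectrally unstable} if some eigenvalue has positive real part.
\end{definition}

Let $\kappa\in\R\setminus\Z$. We write
\begin{equation}\label{def:nu}
\lambda=i(\kappa-\nu),\quad\nu\in\C\setminus\Z,\quad\text{so that}\quad\Re\lambda=\Im\nu.
\end{equation}
We expand $\psi=\sum_{n\in\Z}\psi_n(b)e^{ik_ns}$, where $k_n=\kappa+n$, and define the Fourier multiplier $T$ by
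\begin{equation}\label{def:T}
(T\psi)_n=T_n\psi_n,\quad T_n=\frac{k_n}{n+\nu}.
\end{equation}
Both $T$ and $T^{-1}$ are bounded, and $(\lambda-\partial_s)T=-\partial_s$. Thus $T$ integrates the linearized transport equation along particle paths, a device used for rotational water waves in \cite{HL}.

\begin{lemma}[The stream function formulation]\label{lem:stream}
Suppose that $e^{-i\kappa s}\psi\in H^1(\R/2\pi\Z\times(-\infty,0))$ and that $\psi\neq0$ is a weak solution to
\begin{equation}\label{eqn:psi}
J\Delta\psi=S^2T\psi\quad\text{for $b<0$},\qquad \mathcal N\psi=(T^2+\Omega_0T)\psi\quad\text{at $b=0$}.
\end{equation}
Then $\lambda$ is an eigenvalue with Floquet exponent $\kappa$.
\end{lemma}

\begin{proof}
The operator \eqref{eqn:Laplace} is uniformly elliptic, its coefficients are bounded with all their derivatives, and $\mathcal N$ is its conormal derivative. Since $T$ preserves Sobolev spaces, elliptic regularity shows that all derivatives of $\psi$ are square integrable over one period. Let
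\[
\bu=(\psi_y,-\psi_x)\neq0,\quad m=T\psi,\quad p=T^{-1}\mathcal N\psi-\Omega\psi.
\]
Then $\bu\cdot\nabla\Psi=-\bU\cdot\nabla\psi=\psi_s$, so the first boundary condition in \eqref{eqn:spec} holds. The second is the boundary condition in \eqref{eqn:psi}.

Put $\omega=\operatorname{curl}\bu=-J^{-1}S^2T\psi$. The left side of the momentum equation in \eqref{eqn:spec} equals
\[
\mathbf V=\lambda\bu+\Omega\nabla\psi+\omega\nabla\Psi+\nabla(p+\bU\cdot\bu).
\]
Since $\bu\cdot\nabla\Omega=-J^{-1}S^2\psi_s$ and $\bU\cdot\bu=-\mathcal N\psi$,
\[
\operatorname{curl}\mathbf V=(\lambda-\partial_s)\omega+\bu\cdot\nabla\Omega=0,\qquad
\mathbf V\cdot Z_s=(\lambda-\partial_s)\mathcal N\psi+\Omega\psi_s+p_s=0.
\]
Hence $\partial_s(\mathbf V\cdot Z_b)=0$. Because $\kappa\notin\Z$, this forces $\mathbf V\cdot Z_b=0$, and so $\mathbf V=0$.
\end{proof}

\subsection{Operator formulation}

From now on $\psi$ stands for the sequence $(\psi_n)_{n\in\Z}$ in the space
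\[
X=\Big\{\psi:\sum_n\big(\|\psi_n'\|^2+(1+n^2)\|\psi_n\|^2\big)<\infty\Big\}.
\]
We associate with $\psi$ the sequences
\begin{equation}\label{def:Ahq}
\begin{gathered}
A_n=\psi_n'+k_n\psi_n,\qquad (\bL\psi)_n=A_n-2k_n\psi_n-rA_{n+1},\\
h_n=J^{-1}(\bL\psi)_n,\qquad q_n=h_n-rh_{n-1}.
\end{gathered}
\end{equation}
Up to a factor, $\bL$ is the Cauchy--Riemann operator $\partial_x-i\partial_y$. Telescoping gives
\begin{equation}\label{eqn:telescope}
\sum_{n\geq0}r^n(\bL\psi)_n=\psi_0'-\kappa\psi_0-2\sum_{n\geq1}r^nk_n\psi_n.
\end{equation}
If $\sum_n\|g_n\|^2<\infty$ and $\chi\in X$, a shift of the index gives
\begin{equation}\label{eqn:Green}
\sum_n\int g_n(\bL\chi)_n=\sum_n\int\big((g_n-rg_{n-1})\chi_n'-k_n(g_n+rg_{n-1})\chi_n\big).
\end{equation}

The two expressions differentiated in \eqref{eqn:Laplace} have the $n$-th coefficients $i(\psi_n'-h_n-rh_{n-1})$ and $k_n\psi_n+q_n$, respectively. It follows from \eqref{eqn:Green} that the Dirichlet integral over one period, divided by $2\pi$, is $\mathcal D(\psi,\bar\psi)$, where $\bar\psi=(\bar\psi_n)$ and
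\[
\mathcal D(\psi,\chi)=\sum_n\int J^{-1}(\bL\psi)_n(\bL\chi)_n+\sum_nk_n\psi_n(0)\chi_n(0).
\]
The coefficient matrix in \eqref{eqn:Laplace} has the eigenvalues $1+\Omega\pm S$. Therefore, for real $\kappa$,
\begin{equation}\label{eqn:coercive}
e^{-\ell}\|\psi\|_\kappa^2\leq\mathcal D(\psi,\bar\psi)\leq e^{\ell}\|\psi\|_\kappa^2,
\quad\text{where}\quad \|\psi\|_\kappa^2=\sum_n\big(\|\psi_n'\|^2+k_n^2\|\psi_n\|^2\big).
\end{equation}
The weak solutions to \eqref{eqn:psi} make up the kernel of the symmetric bilinear form
\begin{equation}\label{def:Q}
Q(\psi,\chi)=\sum_n\int\big(J^{-1}(\bL\psi)_n(\bL\chi)_n+T_nS^2\psi_n\chi_n\big)+\sum_nd_n\psi_n(0)\chi_n(0)
\end{equation}
on $X$, where
\[
d_n=k_n-T_n^2-\Omega_0T_n.
\]
This form is holomorphic in $(\nu,\kappa)\in(\C\setminus\Z)\times\C$, and its coefficients are real when $\nu$ and $\kappa$ are. We call a form \emph{invertible} if it induces an isomorphism onto the dual space.

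By \eqref{eqn:Green}, $Q(\psi,\chi)$ vanishes for all $\chi$ supported in the $n$-th component if and only if $q_n\in H^1$ and
\begin{gather}
(\partial+k_n)q_n=-2k_nrh_{n-1}+T_nS^2\psi_n,\label{eqn:q}\\
q_n(0)+d_n\psi_n(0)=0.\label{eqn:qbd}
\end{gather}
If we test only against those $\chi$ with $\chi_n(0)=0$, we get \eqref{eqn:q} alone.

\section{Resonances}\label{sec:resonances}

As $\nu\to0$, the coefficient $T_0=\kappa/\nu$ blows up, while the others remain holomorphic. Let
\[
X_\pm=\{\psi\in X:\psi_n=0\text{ whenever }\pm n\leq0\}.
\]
These two subspaces are orthogonal with respect to $Q$. Let $Q_\pm(\kappa)$ be the restriction of $Q$ to $X_\pm$ at $\nu=0$. Throughout this section $\nu=0$, so that
\begin{equation}\label{eqn:dn}
T_n=\frac{k_n}{n}\quad\text{and}\quad d_n=\frac{k_n}{n^2}(n^2-\mu n-\kappa),\qquad n\neq0.
\end{equation}

\begin{definition}[Resonances]
Let $\kappa>0$. The point $i\kappa$ is \emph{resonant} if $Q_+(\kappa)$ has a nontrivial kernel.
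\end{definition}

We look for resonances near $\kappa=N^2-\mu N$, where $N$ is a large integer. There the quadratic in \eqref{eqn:dn} has the roots $N$ and $\mu-N$. They correspond to short surface waves that travel forward and backward relative to the particles.

\begin{notation*}
In this section, $N$ is sufficiently large depending on $\eps$. The positive constants $c$ and $C$, and those implied by $O(\cdot)$, depend only on $\eps$. We set $X_+^0=\{\psi\in X_+:\psi_N(0)=0\}$ and
\[
W_n=\eps^{\max(N-n,0)},\qquad\rho_n=N\eps^{N+n}+\frac{W_n}{Nn},\qquad n\geq1.
\]
\end{notation*}

\subsection{Forward waves}

Suppose
\begin{equation}\label{A:kappa}
|\kappa-N^2+\mu N|\leq1.
\end{equation}
Then $n^2-\mu n-\kappa$ differs from $(n-N)(n+N-\mu)$ by at most one. Hence, for $n\geq1$ and $n\neq N$,
\begin{equation}\label{eqn:gap}
\frac{k_n}{|d_n|}\leq\frac{2n^2}{|n-N|(n+N)}\leq C\min\Big(\frac{n^2}{N},\,n,\,N\Big).
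\end{equation}

\begin{lemma}[Decay of the harmonics]\label{lem:decay}
Assume \eqref{A:kappa}. Let $\psi\in X_+$ be real and satisfy $Q_+(\psi,\chi)=0$ for all $\chi\in X_+^0$. Then $\|h_0\|\leq CN\eps^N|\psi_N(0)|$ and, for $n\geq1$,
\[
\|\psi_n'\|+k_n\|\psi_n\|\leq CNW_n|\psi_N(0)|,\qquad \|h_n\|+k_n^{-1/2}|q_n(0)|\leq C\rho_n|\psi_N(0)|.
\]
\end{lemma}

\begin{proof}
By hypothesis, \eqref{eqn:q} holds for all $n\geq1$, and \eqref{eqn:qbd} holds for all $n\geq1$ except possibly $N$. Let
\[
M=\sup_{n\geq1}\frac{\|A_n\|}{W_n}<\infty\quad\text{and}\quad y_n=\sqrt{2k_n}\,|\psi_n(0)|.
\]
Expanding the squares,
\[
\|A_n\|^2=\|\psi_n'\|^2+k_n^2\|\psi_n\|^2+\tfrac12y_n^2=\|\psi_n'-k_n\psi_n\|^2+y_n^2.
\]
Since $\psi_n'-k_n\psi_n=Jh_n+rA_{n+1}$, we have $\|A_n\|\leq y_n+\|h_n\|+\eps\|A_{n+1}\|$. Iterating,
\begin{equation}\label{eqn:down}
\|A_n\|\leq\sum_{m\geq n}\eps^{m-n}(y_m+\|h_m\|).
\end{equation}

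Next we estimate $h_n$. For $k>0$ and real $g,\sigma\in L^2$, the equation $(\partial+k)q=-2kg+\sigma$ has exactly one solution in $L^2$. It belongs to $H^1$, and
\begin{equation}\label{eqn:up}
\Big(\|q+g\|^2+\frac{q(0)^2}{2k}\Big)^{1/2}\leq\|g\|+\frac{\|\sigma\|}{k}.
\end{equation}
Indeed, multiplying by $q$ and integrating gives equality when $\sigma=0$, and the inequality when $g=0$. The general case follows by linearity.

We split $h_n=\hat h_n+\tilde h_n$ and $q_n=\hat q_n+\tilde q_n$. Here $\hat h_0=h_0$ and, for $n\geq1$, the functions $\hat q_n,\hat h_n\in L^2$ are defined recursively by
\[
(\partial+k_n)\hat q_n=-2k_nr\hat h_{n-1},\qquad\hat h_n=\hat q_n+r\hat h_{n-1}.
\]
The remainders solve \eqref{eqn:q} with $\tilde h_0=0$. Since $\|T_nS^2\psi_n\|/k_n\leq CMW_n/(N^2n)$ and $W_n$ is nondecreasing, repeated use of \eqref{eqn:up} yields
\begin{equation}\label{eqn:split}
\|\hat h_n\|,\ \frac{|\hat q_n(0)|}{\sqrt{2k_n}}\leq\eps^n\|h_0\|
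\quad\text{and}\quad
\|\tilde h_n\|,\ \frac{|\tilde q_n(0)|}{\sqrt{2k_n}}\leq\frac{CMW_n}{N^2n}.
\end{equation}
By \eqref{eqn:qbd} and \eqref{eqn:gap}, it follows that
\begin{equation}\label{eqn:yn}
y_n\leq\frac{Cn^2\eps^n}{N}\|h_0\|+\frac{CMW_n}{N^2}\quad\text{for $n\neq N$}.
\end{equation}

To control $h_0$, we take $g_n=\hat h_n$ for $n\geq0$, $g_n=0$ for $n<0$, and $\chi=\psi$ in \eqref{eqn:Green}. After an integration by parts,
\[
\sum_{n\geq0}\int J\hat h_n(\hat h_n+\tilde h_n)=\sum_{n\geq1}\hat q_n(0)\psi_n(0).
\]
We drop the nonnegative terms $\int J\hat h_n^2$, $n\geq1$, and use \eqref{eqn:split}, \eqref{eqn:yn} and $\sum_n\eps^nW_n\leq CN\eps^N$. This gives
\[
(1-\eps^2)\|h_0\|\leq\sum_{n\geq1}\eps^n(y_n+\|\tilde h_n\|)\leq\eps^Ny_N+\frac CN\|h_0\|+\frac CN\eps^NM.
\]
Thus $\|h_0\|\leq C\eps^N(y_N+M/N)$.

Finally, we insert these bounds into \eqref{eqn:down}. Since $\sum_{m\geq n}\eps^{m-n}W_m\leq CNW_n$ and $\eps^N\leq W_n$,
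\[
\|A_n\|\leq W_ny_N+C\|h_0\|+\frac CNMW_n\leq CW_n\Big(y_N+\frac MN\Big).
\]
Hence $M\leq Cy_N\leq CN|\psi_N(0)|$ for $N$ large. The lemma now follows from \eqref{eqn:split}.
\end{proof}

\begin{lemma}[The resonance of order $N$]\label{lem:resonance}
There exist $\kappa_N$ with
\begin{equation}\label{def:kappaN}
\frac cN\leq\kappa_N-N^2+\mu N\leq\frac CN
\end{equation}
and a real $\psi^*$ in the kernel of $Q_+(\kappa_N)$ with $\psi^*_N(0)=1$. The form $Q_+(\kappa_N)$ is invertible on $X_+^0$. At $(\nu,\kappa)=(0,\kappa_N)$,
\begin{equation}\label{def:alphabeta}
\alpha:=(\partial_\kappa Q)(\psi^*,\psi^*)=-1+O(N^{-1}),\qquad\beta:=(\partial_\nu Q)(\psi^*,\psi^*)=2N+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{A:kappa}. The form $\mathcal D$ is coercive on $X_+$. The difference $Q_+-\mathcal D$ is compact, because $T_n$ is bounded in $n$ and $S\to0$ as $b\to-\infty$. By Lemma \ref{lem:decay}, the restriction of $Q_+$ to $X_+^0$ has a trivial kernel, so it is invertible. Hence there is a unique $\psi\in X_+$ with $\psi_N(0)=1$ to which Lemma \ref{lem:decay} applies. It depends continuously on $\kappa$, and
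\begin{equation}\label{eqn:dispersion}
Q_+(\psi,\chi)=(d_N+q_N(0))\chi_N(0)\quad\text{for all $\chi\in X_+$}.
\end{equation}
Here $d_N=k_NN^{-2}(N^2-\mu N-\kappa)$, where $k_NN^{-2}=1+O(N^{-1})$, and $|q_N(0)|\leq CN\rho_N\leq C/N$. Thus $d_N+q_N(0)$ vanishes at some $\kappa_N=N^2-\mu N+O(N^{-1})$. We fix this value and set $\psi^*=\psi$.

By Lemma \ref{lem:decay}, \eqref{eqn:qbd} and \eqref{eqn:gap},
\[
|d_n|\psi_n(0)^2\leq CN\rho_n^2\quad\text{and}\quad k_n\psi_n(0)^2\leq CN^2\rho_n^2\quad\text{for $n\neq N$}.
\]
We also have the elementary bounds
\[
\frac{W_n}{n}\leq\frac CN,\quad\sum_{n\geq1}\rho_n^2\leq\frac C{N^3},\quad\sum_{n\geq1}\frac{\rho_n^2}{n^2}\leq\frac C{N^5},\quad\sum_{n\geq1}\frac1{k_n^2}\leq\frac C{N^2}.
\]
Since $\|\psi_N'\|\leq CN$, we have $\psi_N\geq1/2$ for $-cN^{-2}\leq b\leq0$. We take $\chi=\psi$ in \eqref{eqn:dispersion} and use $T_n>0$ to find
\[
-d_N=q_N(0)\geq T_N\int S^2\psi_N^2-\sum_{n\neq N}|d_n|\psi_n(0)^2\geq\frac cN-\frac C{N^2}.
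\]
This proves the lower bound in \eqref{def:kappaN}.

Differentiating \eqref{def:Q},
\begin{align*}
\alpha&=-2\sum_{n\geq0}\int h_n(\psi_n+r\psi_{n+1})+\sum_{n\geq1}\frac1n\int S^2\psi_n^2+\sum_{n\geq1}\Big(1-\frac{2T_n+\Omega_0}{n}\Big)\psi_n(0)^2,\\
\beta&=-\sum_{n\geq1}\frac{k_n}{n^2}\int S^2\psi_n^2+\sum_{n\geq1}\frac{k_n}{n^2}(2T_n+\Omega_0)\psi_n(0)^2.
\end{align*}
The boundary terms with $n=N$ are $-1+O(N^{-1})$ and $2N+O(1)$, respectively. The other boundary terms sum to at most $CN^2\sum\rho_n^2$ in $\alpha$ and $CN^4\sum\rho_n^2/n^2$ in $\beta$, and both are $O(N^{-1})$. Since $\sum\|h_n\|^2\leq CN^{-3}$ and $\|\psi_n\|\leq CNW_n/k_n$, the integrals contribute $O(N^{-1})$ to $\alpha$ and $O(1)$ to $\beta$.
\end{proof}

\begin{definition}[Admissible orders]\label{def:admissible}
A large integer $N$ is \emph{admissible} if $\kappa_N\notin\Z$.
\end{definition}

If $\mu\in\Z$, every large $N$ is admissible by \eqref{def:kappaN}. If $\mu\notin\Z$, then $\kappa_{N+1}-\kappa_N=2N+1-\mu+O(N^{-1})$ is not an integer. In either case, at least one of any two consecutive large integers is admissible.

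\subsection{Backward waves}

When $\mu$ is an integer, the backward wave is almost resonant at $\kappa_N$ as well. The lower bound in \eqref{def:kappaN} rules out an exact coincidence.

\begin{lemma}[No backward resonance]\label{lem:backward}
If $N$ is admissible, then $Q_-(\kappa_N)$ is invertible on $X_-$.
\end{lemma}

\begin{proof}
Let $\kappa=\kappa_N$. We work with real sequences and the norm $\|\cdot\|_\kappa$, which is equivalent to that of $X$ because $\kappa\notin\Z$. Since $|k_n|\sup\psi_n^2\leq\|\psi_n'\|^2+k_n^2\|\psi_n\|^2$,
\begin{equation}\label{eqn:interior}
|T_n|\int S^2\psi_n^2\leq\frac{C}{|n|(1+|k_n|)}\big(\|\psi_n'\|^2+k_n^2\|\psi_n\|^2\big).
\end{equation}
The factor on the right is $O(N^{-2})$, because $|n|+|k_n|\geq\kappa$. Let $I=\{n\in\Z:-\kappa/2<n\leq-1\}$. For $n\leq-\kappa/2$ we have $|T_n|\leq1$, and hence $|d_n-k_n|\leq C|T_n|\leq CN^{-2}|k_n|$.

Let $n_0=-\lfloor3\kappa/4\rfloor$. Given $z\in\R^I$, extended by zero outside $I$, we define $\bF z\in X_-$ as follows. Its components vanish for $n<n_0$. For $n=-1,-2,\dots,n_0$ in turn, they solve
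\[
(\bL\bF z)_n=0,\qquad(\bF z)_n(0)=k_n^{-1/2}z_n.
\]
These solutions lie in $H^1$, since $k_n\geq\kappa/4$. As in the proof of \eqref{eqn:down}, they satisfy $\|A_n\|\leq\sqrt2|z_n|+\eps\|A_{n+1}\|$. Hence $\|\bF z\|_\kappa\leq C|z|$. The only nonzero component of $\bL\bF z$ is $-rA_{n_0}$, and its norm is at most $C\eps^{\kappa/4}|z|$.

Every $\psi\in X_-$ can be written uniquely as $\chi+\bF z$ with $\chi_n(0)=0$ for $n\in I$, and $\|\psi\|_\kappa$ is comparable to $\|\chi\|_\kappa+|z|$. The bounds above show that
\begin{equation}\label{eqn:Q-}
Q_-(\psi,\psi)=\mathcal D(\chi,\chi)+\sum_{n\in I}\frac{d_n}{k_n}z_n^2+\mathcal R(\psi,\psi),\quad\text{where}\quad\|\mathcal R\|\leq CN^{-2}.
\end{equation}
By \eqref{eqn:dn} and \eqref{def:kappaN},
\[
\frac{d_n}{k_n}=\frac{(n-N)(n+N-\mu)-\theta}{n^2},\quad\text{where}\quad\frac cN\leq\theta\leq\frac CN.
\]
Thus $|d_n/k_n|\geq c/N$ for all $n\in I$ other than $\mu-N$. If $\mu\notin\Z$, the first two terms on the right side of \eqref{eqn:Q-} define a form whose inverse is $O(N)$, and the lemma follows.

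Suppose $\mu\in\Z$. Let $N'=\mu-N$, and let $\varphi=\bF z$ for the unit vector $z$ supported at $N'$. By the preceding argument, $Q_-$ is invertible on the subspace $z_{N'}=0$, with an inverse of size $O(N)$. The components of $\varphi$ are confined to $n_0\leq n\leq N'$, where $T_n<0$ and the factor in \eqref{eqn:interior} is $O(N^{-3})$. Also, $\varphi_n(0)=0$ for $n\neq N'$. Therefore $\|\mathcal R(\varphi,\cdot)\|\leq CN^{-3}$ and $\mathcal R(\varphi,\varphi)\leq C\eps^{\kappa/2}$. The Schur complement in the direction of $\varphi$ is then at most
\[
-\frac{\theta}{N'^2}+C\eps^{\kappa/2}+CN^{-5}<0.
\]
Hence $Q_-$ is invertible in this case too.
\end{proof}

\subsection{The coupling coefficient}

The sequence $\psi^*$ solves the equations for all harmonics except the zeroth. The defect in that harmonic is
\begin{equation}\label{def:w}
w:=(J\Delta\psi^*)_0=(\partial+\kappa_N)h_0,
\end{equation}
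where $h_0=q_0$ is formed from $\psi^*$ as in \eqref{def:Ahq}. This function forces the vortical modes.

\begin{lemma}[The coupling does not vanish]\label{lem:coupling}
We have $w/S^2\in H^1$, $\|w/S\|\leq CN^4\eps^N$, and
\begin{equation}\label{eqn:w(0)}
w(0)=-4N^5\eps^N(1+O(N^{-1})).
\end{equation}
\end{lemma}

\begin{proof}
We write $\psi=\psi^*$ and $\kappa=\kappa_N$. Since $h_{-1}=0$, we have $\sum_{n\geq0}r^nq_n=J\sum_{n\geq0}r^nh_n$. Thus \eqref{eqn:telescope} and \eqref{def:Ahq} give
\begin{equation}\label{eqn:series}
\begin{gathered}
q_0=-\sum_{n\geq1}r^n(q_n+2k_n\psi_n),\qquad h_n=\sum_{m=0}^nr^{n-m}q_m,\\
A_n=\sum_{m\geq n}r^{m-n}(Jh_m+2k_m\psi_m).
\end{gathered}
\end{equation}
For $n\geq1$, the $H^1$ norms of $\psi_n$ and, by \eqref{eqn:q}, of $q_n$ grow at most polynomially in $n$. By \eqref{eqn:series}, $q_0\in H^1$, and $h_n$ and $A_n$ belong to $H^1$ with polynomially bounded norms. We apply $\partial+\kappa$ to the first series. Using $(\partial+\kappa)r^n=r^n(\partial+k_n)$ and \eqref{eqn:q}, we obtain the exact formula
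\begin{equation}\label{eqn:w}
w=-\sum_{n\geq1}r^n\big(2k_nA_n-2k_nrh_{n-1}+T_nS^2\psi_n\big).
\end{equation}
By Lemma \ref{lem:decay}, it follows that $\|w/S\|\leq CN\sum_n\eps^nk_nW_n\leq CN^4\eps^N$.

Every term in \eqref{eqn:w} contains the factor $r^2$, except for $2k_1rA_1$. Since $A_1=J(q_1+rh_0)+2k_1\psi_1+rA_2$, the claim $w/S^2\in H^1$ reduces to $q_1/r,\psi_1/r\in H^1$. These functions satisfy
\[
(\partial+k_1+1)\frac{q_1}r=-2k_1h_0+T_1\frac{S^2}{r}\psi_1,\qquad
(\partial-\kappa)\frac{\psi_1}r=J\Big(\frac{q_1}r+h_0\Big)+A_2.
\]
The first equation has a solution in $H^1$. That solution is $q_1/r$, because \eqref{eqn:q} has only one solution in $L^2$. The right side of the second equation is then in $L^2$, and all its solutions belong to $H^1$ because $\kappa>0$.

It remains to evaluate \eqref{eqn:w} at $b=0$. For $a=1,3$, the definition of $\rho_n$ gives
\[
\sum_{n\geq1}n^ak_n^{3/2}\eps^n\rho_n\leq CN^3(N+N^{a-1})\eps^N.
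\]
We use $|q_n(0)|\leq Ck_n^{1/2}\rho_n$ and, for $n\neq N$, $k_n|\psi_n(0)|\leq Cn^2N^{-1}|q_n(0)|$. It follows that
\begin{equation}\label{eqn:sum1}
\sum_{n\geq1}nk_n\eps^n|q_n(0)|+\sum_{n\geq1,\,n\neq N}nk_n^2\eps^n|\psi_n(0)|\leq CN^4\eps^N.
\end{equation}
The first formula in \eqref{eqn:series} now gives $\kappa|q_0(0)|\leq CN^4\eps^N$. The second gives
\begin{equation}\label{eqn:sum2}
\sum_{n\geq0}(1+n)k_n\eps^n|h_n(0)|\leq C\sum_{m\geq0}(1+m)k_m\eps^m|q_m(0)|\leq CN^4\eps^N.
\end{equation}
Hence the last two terms in \eqref{eqn:w} contribute $O(N^4\eps^N)$ to $w(0)$. By the third formula in \eqref{eqn:series},
\[
\sum_{n\geq1}\eps^nk_nA_n(0)=\sum_{m\geq1}(k_1+\dots+k_m)\,\eps^m\big((1-\eps^2)h_m(0)+2k_m\psi_m(0)\big).
\]
The term containing $\psi_N(0)=1$ equals $2N^5\eps^N(1+O(N^{-1}))$. Since $k_1+\dots+k_m\leq mk_m$, the others sum to $O(N^4\eps^N)$ by \eqref{eqn:sum1} and \eqref{eqn:sum2}. This proves \eqref{eqn:w(0)}.
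\end{proof}

By \eqref{def:alphabeta} and Lemma \ref{lem:coupling},
\begin{equation}\label{def:K}
K:=\beta\kappa_N-\|w/S\|^2=2N^3(1+O(N^{-1})).
\end{equation}
We define the \emph{instability index}
\begin{equation}\label{def:ind}
\ind(\eps,N):=\frac{\ell\,w(0)^2}{2\pi^2S_0^3K}=\frac{4\ell}{\pi^2S_0^3}N^7\eps^{2N}(1+O(N^{-1})).
\end{equation}
It is positive for $N$ large, and it tends to zero as $N\to\infty$.

\section{The Evans function near resonances}\label{sec:Evans}

In this section, we fix an admissible $N$ and write $\kappa_*=\kappa_N$. Constants may now depend on $N$. We set
\[
\tau=T_0=\frac\kappa\nu\quad\text{and}\quad\langle u,v\rangle=\int S^2uv,
\]
and we let $L^2_S$ be the space with the norm $\|Su\|$.

\subsection{Reduction to the zeroth harmonic}

For $u\in H^1_0$, define $\bP u\in X$ by $(\bP u)_n=r^{|n|}u$. The corresponding stream function is $ue^{i\kappa s}/(1+\Omega-S\cos s)$. This choice cancels the dependence on $s$ in the coefficient of $\psi_{bb}$ in \eqref{eqn:Laplace}.

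\begin{lemma}[The principal part]\label{lem:lift}
For $u\in H_0^1$ and $\chi\in X$,
\begin{align}
Q(\bP u,\chi)&=\int(u'\chi_0'+\kappa^2u\chi_0)+\tau\langle u,\chi_0\rangle+\langle u,\mathbf G\chi\rangle,\label{eqn:lift1}\\
Q(\bP u,\bP u)&=\int(u'^2+\kappa^2u^2)+\tau\langle u,u\rangle+\langle u,Vu\rangle.\label{eqn:lift2}
\end{align}
Here $\mathbf G:X\to L^2_S$ is a bounded operator and $V$ is a bounded function of $b$. Both are holomorphic in $(\nu,\kappa)$ for $|\nu|<1$.
\end{lemma}

\begin{proof}
By \eqref{def:Ahq},
\[
J^{-1}(\bL\bP u)_n=\begin{cases}
r^n(u'-\kappa u)-2(\kappa+n+1)J^{-1}r^{n+2}u,&n\geq0,\\
2(|n|-\kappa)J^{-1}r^{|n|}u,&n\leq-1.
\end{cases}
\]
Apart from $r^n(u'-\kappa u)$, these terms form a sequence of norm at most $C\|Su\|$ in $\ell^2(\Z;L^2)$. By \eqref{eqn:telescope} and $u(0)=0$,
\[
\sum_{n\geq0}\int r^n(u'-\kappa u)(\bL\chi)_n=\int(u'\chi_0'+\kappa^2u\chi_0)+2\int u\,(\partial+\kappa)\sum_{n\geq1}r^nk_n\chi_n.
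\]
The last integral is at most $C\|Su\|\|\chi\|_X$. So are the terms of \eqref{def:Q} that contain $T_n$ with $n\neq0$, and the boundary terms vanish. This proves \eqref{eqn:lift1}.

Since $J\sum_{n\geq0}r^{2n}=1$, we also have
\[
Q(\bP u,\bP u)=\int\big((u'-\kappa u)^2+V_1uu'+V_2u^2\big)+\tau\langle u,u\rangle,
\]
where $V_1$, $V_1'$ and $V_2$ are $O(r^2)$. An integration by parts gives \eqref{eqn:lift2}.
\end{proof}

\begin{lemma}[Lyapunov--Schmidt reduction]\label{lem:reduction}
For $(\nu,\kappa)$ near $(0,\kappa_*)$ and $\nu\neq0$, the kernel of $Q$ is isomorphic to the kernel of the quadratic form
\begin{equation}\label{eqn:reduced}
\int(u'^2+\kappa^2u^2)+\tau\langle u,u\rangle+\langle u,Ru\rangle+2z\langle f,u\rangle+Ez^2,\qquad(u,z)\in H_0^1\times\C.
\end{equation}
Here $R$ is a bounded operator on $L^2_S$, $f\in L_S^2$ and $E\in\C$. They are holomorphic in a full neighborhood of $(0,\kappa_*)$, and real for real $(\nu,\kappa)$. Moreover,
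\begin{equation}\label{eqn:fE}
\begin{gathered}
f(0,\kappa_*)=f_*:=-w/S^2,\\
E=\alpha(\kappa-\kappa_*)+\beta\nu+O(|\nu|^2+|\kappa-\kappa_*|^2).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi\in X$ have the single nonzero component $\varphi_0=e^{2b}$. For $\nu\neq0$, every $\psi\in X$ has a unique decomposition
\[
\psi=\bP u+z\psi^*+\nu a\varphi+\chi,\qquad u\in H^1_0,\quad z,a\in\C,\quad\chi\in X_-\oplus X_+^0.
\]
Note that $\nu T_0=\kappa$ and $\nu^2d_0=\kappa\nu^2-\kappa^2-\Omega_0\kappa\nu$. Hence, in these variables, all terms of $Q$ other than $\tau\langle u,u\rangle$ are holomorphic at $\nu=0$. The terms that couple $u$ to $(z,a,\chi)$ are continuous in $u\in L_S^2$. This follows from \eqref{eqn:lift1} and from $\int(u'\varphi_0'+\kappa^2u\varphi_0)=(\kappa^2-4)\int e^{2b}u$.

At $(0,\kappa_*)$, the block corresponding to $(a,\chi)$ is the direct sum of $-\kappa_*^2a^2$, $Q_-(\kappa_*)$ and the restriction of $Q_+(\kappa_*)$ to $X_+^0$. It is invertible by Lemmas \ref{lem:resonance} and \ref{lem:backward}, and remains so nearby. Eliminating $(a,\chi)$ and using \eqref{eqn:lift2}, we arrive at \eqref{eqn:reduced}.

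The coupling between $z$ and $(a,\chi)$ vanishes at $(0,\kappa_*)$. Thus $E$ agrees with $Q(\psi^*,\psi^*)$ to first order, and $\langle f(0,\kappa_*),u\rangle=Q(\psi^*,\bP u)$. Only the zeroth component of $\bP u$ contributes to the latter, which equals $\int h_0(u'-\kappa_*u)=-\int wu$.
\end{proof}

\subsection{Vortical modes}

Let $H$ be the self-adjoint operator in $L^2_S$ defined by the form $\int(|u'|^2+\kappa_*^2|u|^2)$ on $H^1_0$. It has compact resolvent. Let $0<\Lambda_1<\Lambda_2<\cdots$ be its eigenvalues, and let $e_1,e_2,\dots$ be real orthonormal eigenfunctions.

\begin{lemma}[The spectrum of $H$]\label{lem:H}
As $j\to\infty$,
\[
\Lambda_j=\frac{\pi^2}{\ell^2}\Big(j+\frac{\kappa_*}2-\frac14\Big)^2+O(1).
\]
If $g\in H^1$ is real, then $\Lambda_j\langle g,e_j\rangle^2\to2S_0g(0)^2/\ell$.
\end{lemma}

The proof uses classical arguments and is given in Appendix \ref{app:H}. Let
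\[
f_j=\langle f_*,e_j\rangle,\qquad g_j=\frac{2\pi^2j}{\ell^2},\qquad\delta_j=\frac{g_j}{\Lambda_j^2}=\frac{2\ell^2}{\pi^2j^3}(1+O(j^{-1})).
\]
Thus $g_j$ is the asymptotic spacing of the eigenvalues. Since $f_*\in H^1$, $f_*(0)=-w(0)/S_0^2$ and $\Lambda_j/g_j^2\to\ell^2/(4\pi^2)$, Lemma \ref{lem:H} and \eqref{def:ind} imply
\begin{equation}\label{eqn:fj}
f_j=O(j^{-1})\quad\text{and}\quad\frac{f_j^2}{g_j\delta_j}\to K\,\ind(\eps,N)\quad\text{as $j\to\infty$}.
\end{equation}

\subsection{Expansion of the Evans function}

The $j$-th vortical mode occurs near $\tau=-\Lambda_j$. To find the Floquet exponent at which the surface wave meets it, we set
\[
G_j(\tau)=\sum_{n\geq1,\,n\neq j}\frac{f_n^2}{\Lambda_n+\tau},\qquad
\hat\nu_j=-\frac{\kappa_*}{\Lambda_j},\qquad
\hat\kappa_j=\kappa_*+\frac{G_j(-\Lambda_j)-\beta\hat\nu_j}{\alpha}.
\]
We then rescale by
\begin{equation}\label{def:scaling}
\tau=-\Lambda_j+g_j\zeta,\qquad\kappa=\hat\kappa_j+\frac K\alpha\delta_j\gamma,\qquad\nu=\frac\kappa\tau,
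\end{equation}
where $(\zeta,\gamma)$ lies in the polydisc $\mathbb D=\{|\zeta|<1/2,\ |\gamma|<1\}\subset\C^2$.

\begin{lemma}[The Evans function and its limit]\label{lem:Evans}
For $j$ large, there is a holomorphic function $D_j$ on $\mathbb D$, real for real arguments, that vanishes exactly where $Q$ has a nontrivial kernel. As $j\to\infty$,
\begin{equation}\label{eqn:limit}
D_j(\zeta,\gamma)\to D_\infty(\zeta,\gamma):=\zeta(\zeta-\gamma)+\ind(\eps,N)\,\pi\zeta\cot(\pi\zeta)
\end{equation}
uniformly on $\mathbb D$.
\end{lemma}

\begin{proof}
All estimates below are uniform on $\mathbb D$. By Lemma \ref{lem:H}, for $j$ large,
\begin{equation}\label{eqn:spacing}
|\Lambda_n+\tau|\geq c|n^2-j^2|\quad\text{for $n\neq j$}.
\end{equation}
Together with \eqref{eqn:fj}, this gives $G_j=O(j^{-2})$. Hence $\nu$ and $\kappa-\kappa_*$ are $O(j^{-2})$, and so is $f-f_*$ in $L^2_S$. By \eqref{def:scaling} and \eqref{eqn:fE},
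\begin{equation}\label{eqn:nuE}
\begin{aligned}
\nu&=\hat\nu_j-\kappa_*\delta_j\zeta+O(j^{-4}),\\
E&=G_j(-\Lambda_j)+\delta_j(K\gamma-\beta\kappa_*\zeta)+O(j^{-4}).
\end{aligned}
\end{equation}

We equip $H_0^1$ with the norm $\|u\|_j^2=\sum_n(1+\Lambda_n/\Lambda_j)|\langle u,e_n\rangle|^2$. The part of \eqref{eqn:reduced} that is quadratic in $u$ is the form of $H+\tau$ plus
\[
B(u,u)=(\kappa^2-\kappa_*^2)\int u^2+\langle u,Ru\rangle,
\]
and $B$ is bounded in $\|\cdot\|_j$ uniformly in $j$. On the subspace $\langle u,e_j\rangle=0$, the form of $H+\tau$ has an inverse of norm
\[
\sup_{n\neq j}\frac{1+\Lambda_n/\Lambda_j}{|\Lambda_n+\tau|}=O(j^{-1}).
\]
Hence $H+\tau+B$ has an inverse $\mathcal G$ on this subspace, also of norm $O(j^{-1})$. The function $u^0=\sum_{n\neq j}f_ne_n/(\Lambda_n+\tau)$ satisfies
\[
\|u^0\|_j^2\leq\frac C{j^2}\sum_{n\neq j}\frac1{n^2(n-j)^2}=O(j^{-4}).
\]
The resolvent identity $\mathcal Gf_*=u^0-\mathcal GBu^0$ shows that $\|\mathcal Gf_*\|_j$ and $\|\mathcal Gf\|_j$ are $O(j^{-2})$. Since $\mathcal G$ is symmetric,
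\[
\langle f,\mathcal Gf\rangle=\langle f_*,u^0\rangle-B(u^0,\mathcal Gf_*)+\langle f-f_*,\mathcal G(f+f_*)\rangle=G_j(\tau)+O(j^{-4}).
\]
Eliminating this subspace from \eqref{eqn:reduced} leaves a symmetric $2\times2$ matrix, acting on $(\langle u,e_j\rangle,z)$, with the entries
\begin{equation}\label{eqn:matrix}
\begin{aligned}
M_{11}&=\Lambda_j+\tau+B(e_j,e_j)-B(e_j,\mathcal GBe_j)=g_j\zeta+O(1),\\
M_{12}&=\langle f,e_j\rangle-B(e_j,\mathcal Gf)=f_j+O(j^{-2}),\\
M_{22}&=E-\langle f,\mathcal Gf\rangle=E-G_j(\tau)+O(j^{-4}).
\end{aligned}
\end{equation}
We define
\[
D_j=\frac{M_{12}^2-M_{11}M_{22}}{Kg_j\delta_j}.
\]
This function has the properties stated, and it remains to find its limit.

Write $\iota=\ind(\eps,N)$. We have
\[
\frac{G_j(-\Lambda_j)-G_j(\tau)}{\delta_j}=\zeta\sum_{n\neq j}\frac{f_n^2\Lambda_j^2}{(\Lambda_n-\Lambda_j)(\Lambda_n+\tau)}.
\]
For $n\leq j/2$, the summand is bounded by $Cf_n^2$, and it tends to $f_n^2$ when $n$ is fixed. For $n=j+m>j/2$, it is bounded by $C/m^2$. When $m$ is fixed, it tends to $K\iota/(m(m+\zeta))$, by \eqref{eqn: fj} and $(\Lambda_{j+m}-\Lambda_j)/g_j\to m$. Now
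\[
\sum_nf_n^2=\|w/S\|^2\quad\text{and}\quad\sum_{m\neq0}\frac{\zeta}{m(m+\zeta)}=\frac1\zeta-\pi\cot(\pi\zeta).
\]
By dominated convergence, \eqref{eqn:nuE} and \eqref{def:K},
\[
\frac{M_{22}}{K\delta_j}\to\gamma-\zeta+\iota\Big(\frac1\zeta-\pi\cot(\pi\zeta)\Big).
\]
Since $M_{11}/g_j\to\zeta$ and $M_{12}^2/(Kg_j\delta_j)\to\iota$, we obtain \eqref{eqn:limit}.
\end{proof}

\begin{remark*}[Krein signature]
Because $K>0$, the diagonal entries in \eqref{eqn:matrix} vary in opposite directions with $\zeta$. In other words, the forward wave and the vortical modes have opposite Krein signatures, the classical condition for a collision to destabilize a wave \cite{MS}. That condition is only necessary. Lemma \ref{lem:coupling} supplies the other ingredient, $M_{12}\neq0$.
\end{remark*}

\section{Spectral instability near resonances}\label{sec:instability}

We now follow the two-step argument of \cite[Section 6.1]{HY2}. It is needed on a fixed polydisc rather than for germs, so we include the proof.

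\begin{lemma}[Two Weierstrass polynomials]\label{lem:Weierstrass}
Let $D$ be holomorphic on $\mathbb D$ and real for real arguments. If $\sup_{\mathbb D}|D-\zeta(\zeta-\gamma)|$ is smaller than an absolute constant, then the following hold.
\begin{itemize}
\item For $|\zeta|<1/4$ and $|\gamma|<1/8$, $D$ is the product of $\zeta^2+a_1(\gamma)\zeta+a_0(\gamma)$ and a nonvanishing holomorphic function.
\item For $|\gamma|<1/10$, the discriminant $\Delta_1=a_1^2-4a_0$ is the product of a real polynomial $\gamma^2+b_1\gamma+b_0$, with both roots in that disc, and a holomorphic function that is positive for real $\gamma$.
\item The coefficients $a_0$, $a_1$, $b_0$, $b_1$ depend continuously on $D$ in the uniform norm.
\end{itemize}
If $D=\zeta(\zeta-\gamma)+\iota\,\pi\zeta\cot(\pi\zeta)$ with $\iota$ real and small, then
\begin{equation}\label{eqn:coefficients}
a_0=\iota+O(\iota^2),\quad a_1=-\gamma+O(|\iota\gamma|+\iota^2),\quad b_1=0,
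\end{equation}
and
\begin{equation}\label{eqn:disc2}
\Delta_2:=b_1^2-4b_0=16\iota+O(\iota^2).
\end{equation}
\end{lemma}

\begin{proof}
For $|\zeta|=1/4$ and $|\gamma|\leq1/8$, we have $|\zeta(\zeta-\gamma)|\geq1/32$. By Rouch\'e's theorem, $D(\cdot,\gamma)$ has exactly two zeros in $|\zeta|<1/4$. Their power sums are the contour integrals $\frac1{2\pi i}\oint\zeta^mD_\zeta/D\,d\zeta$. Hence $a_0$ and $a_1$ are holomorphic, real for real $\gamma$, and continuous in $D$. In particular, $\Delta_1$ is uniformly close to $\gamma^2$. The same argument on $|\gamma|=1/10$ gives the second factorization, with a cofactor uniformly close to $1$.

For the last assertion, put $\phi(\zeta)=\pi\zeta\cot(\pi\zeta)=1+O(\zeta^2)$. The coefficients are holomorphic in $\iota$. To first order in $\iota$, the Weierstrass polynomial is $\zeta(\zeta-\gamma)$ plus $\iota$ times the remainder of $\phi$ on division by $\zeta(\zeta-\gamma)$. This remainder is $1+\zeta(\phi(\gamma)-1)/\gamma$, which gives $a_0$ and $a_1$. Thus $\Delta_1=\gamma^2-4\iota+O(|\iota\gamma^2|+\iota^2)$. Since $D(-\zeta,-\gamma)=D(\zeta,\gamma)$, the function $\Delta_1$ is even. Hence $b_1=0$ and $b_0=-4\iota+O(\iota^2)$.
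\end{proof}

\begin{theorem}[Spectral instability at every steepness]\label{thm:main}
For every $\eps\in(0,1)$, Gerstner's wave of steepness $\eps$ is spectrally unstable in the sense of Definition \ref{def:instability}, and its unstable eigenvalues form an unbounded set.

More precisely, let $N\geq N_0(\eps)$ be admissible and let $j\geq j_0(\eps,N)$. Then there is a nonempty open interval $\varGamma_{N,j}\subset\R\setminus\Z$ with the following properties.
\begin{itemize}
\item For each $\kappa\in\varGamma_{N,j}$, there are eigenvalues $\lambda(\kappa)$ and $-\overline{\lambda(\kappa)}$ with Floquet exponent $\kappa$, where $\Re\lambda(\kappa)>0$.
\item They depend continuously on $\kappa$ and meet on the imaginary axis at both ends of $\varGamma_{N,j}$, so that they trace a closed curve.
\item As $j\to\infty$, the interval converges to $\kappa_N$ and the curve converges to $i\kappa_N$.
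\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{def:ind}, we can choose $N_0$ so that $\iota=\ind(\eps,N)$ is positive, Lemma \ref{lem:Weierstrass} applies to $D_\infty$, and \eqref{eqn:disc2} is positive. By Lemma \ref{lem:Evans}, for $j$ large Lemma \ref{lem:Weierstrass} also applies to $D_j$, and the corresponding $\Delta_2$ is positive. Hence $\Delta_1$ has two real zeros $\gamma_-<\gamma_+$, and it is negative between them.

For $\gamma\in(\gamma_-,\gamma_+)$, the function $D_j(\cdot,\gamma)$ thus has the nonreal conjugate zeros
\[
\zeta_\pm(\gamma)=\tfrac12\big(-a_1(\gamma)\pm i\sqrt{-\Delta_1(\gamma)}\big).
\]
They meet on the real axis at $\gamma=\gamma_\pm$. Let $\varGamma_{N,j}$ be the image of $(\gamma_-,\gamma_+)$ under \eqref{def:scaling}. It lies within $O(j^{-2})$ of $\kappa_N$, so it contains no integer for $j$ large. The corresponding values $\nu=\kappa/(-\Lambda_j+g_j\zeta_\pm)$ are nonreal, conjugate to each other, and $O(j^{-2})$. By Lemmas \ref{lem:Evans} and \ref{lem:stream}, both give eigenvalues $\lambda=i(\kappa-\nu)$, and $\Re\lambda=\Im\nu$.

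The unstable eigenvalues form an unbounded set because infinitely many $N$ are admissible and $\kappa_N\to\infty$.
\end{proof}

\begin{corollary}[Shape and size of the isolas]\label{cor:ellipse}
Let $\sigma_j=\hat\kappa_j-\hat\nu_j$. After increasing $j_0(\eps,N)$, the closed curve in Theorem \ref{thm:main} satisfies
\begin{equation}\label{eqn:ellipse}
(\Re\lambda)^2+\Big(\frac{\Im\lambda-\sigma_j}{4N}\Big)^2=\bigg(\frac{4\ell^{5/2}}{\pi^3S_0^{3/2}}\,\frac{N^{11/2}\eps^N}{j^3}\bigg)^2(1+O(N^{-1})),
\end{equation}
and it crosses the line $\Im\lambda=\sigma_j$. The implied constant depends only on $\eps$.
\end{corollary}

\begin{proof}
Let $\iota=\ind(\eps,N)$. Take $j$ so large that the coefficients $a_0$, $a_1$, $b_0$, $b_1$ of $D_j$ are within $\iota^2$ of those of $D_\infty$. By \eqref{eqn:coefficients} and \eqref{eqn:disc2}, we have $\gamma_\pm=\pm2\sqrt\iota\,(1+O(\iota))$ and, along the curve,
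\[
|\zeta|^2=a_0=\iota(1+O(\iota))\quad\text{and}\quad\gamma=2\Re\zeta+O(\iota^{3/2}).
\]
By \eqref{def:scaling} and \eqref{eqn:nuE},
\[
\frac{\lambda-i\sigma_j}{\kappa_N\delta_j}=i\Big(\frac{K}{\alpha\kappa_N}\gamma+\zeta\Big)+o(1)\quad\text{as $j\to\infty$}.
\]
Here $K/(\alpha\kappa_N)=-2N+O(1)$. Hence, for $j$ large,
\[
\frac{\Re\lambda}{\kappa_N\delta_j}=-\Im\zeta+O\Big(\frac{\sqrt\iota}N\Big)\quad\text{and}\quad
\frac{\Im\lambda-\sigma_j}{4N\kappa_N\delta_j}=-\Re\zeta+O\Big(\frac{\sqrt\iota}N\Big).
\]
The second expression has opposite signs at $\gamma_-$ and $\gamma_+$. The left side of \eqref{eqn:ellipse} equals $\kappa_N^2\delta_j^2\iota\,(1+O(N^{-1}))$. It remains to substitute \eqref{def:kappaN}, \eqref{def:ind} and the asymptotics of $\delta_j$.
\end{proof}

\begin{corollary}[Periodic and finite-energy perturbations]\label{cor:packets}
Let $\eps\in(0,1)$. For every sufficiently large integer $m$, the linearized equations have an exponentially growing solution of period $2\pi m$ in $x$. They also have a smooth solution whose kinetic energy over the whole fluid is finite at each time and grows exponentially.
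\end{corollary}

\begin{proof}
Fix one interval $\varGamma_{N,j}$. For $m$ large it contains a point of $m^{-1}\Z$, which gives the first assertion.

On $\varGamma_{N,j}$, the zeros $\zeta_\pm$ are simple, so the matrix \eqref{eqn:matrix} has rank one there. Hence the unstable solution $(\bu_\kappa,p_\kappa)$ to \eqref{eqn:spec} can be chosen to depend continuously on $\kappa$, in every Sobolev norm by elliptic regularity. Let $\varGamma'\subset\varGamma_{N,j}$ be a compact interval of positive length. Its length is less than one. Integrating $e^{\lambda(\kappa)t}(\bu_\kappa,p_\kappa)$ over $\kappa\in\varGamma'$ gives a smooth solution to the linearized equations. By Parseval's identity over the period cells, its kinetic energy is $\int_{\varGamma'}e^{2t\Re\lambda(\kappa)}\mathcal E(\kappa)\,d\kappa$, where $\mathcal E(\kappa)>0$ is the kinetic energy of $\bu_\kappa$ in one cell.
\end{proof}

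\appendix

\section{The vortical eigenvalue problem}\label{app:H}

We prove Lemma \ref{lem:H}. Let $\xi=\log\frac{1+r}{1-r}\in(0,\ell)$, so that $d\xi/db=S=\sinh\xi$. The Liouville transformation $v=S^{1/2}u$ is unitary from $L^2_S$ onto $L^2(0,\ell)$. It carries $H$ to the Friedrichs extension of
\[
-\frac{d^2}{d\xi^2}+U(\xi),\quad\text{where}\quad U=\frac{\kappa_*^2-\frac14}{\sinh^2\xi}+\frac14=\frac{\kappa_*^2-\frac14}{\xi^2}+U_1(\xi),
\]
and $U_1$ is smooth on $[0,\ell]$. Without $U_1$, the eigenvalues are $(z_j/\ell)^2$, where $z_j$ is the $j$-th positive zero of the Bessel function of the first kind of order $\kappa_*$. McMahon's formula \cite[Section 15.53]{Watson} states that $z_j=(j+\kappa_*/2-1/4)\pi+O(j^{-1})$. By the min-max principle, $U_1$ changes each eigenvalue by $O(1)$. This proves the first assertion.

Let $v=S^{1/2}e_j$. The point $\xi=0$ is a regular singular point, and $v=O(\xi^{\kappa_*+1/2})$ and $v_\xi=O(\xi^{\kappa_*-1/2})$ there. We multiply the eigenvalue equation by $2\xi v_\xi+v$ and integrate, obtaining Rellich's identity
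\[
\ell\,v_\xi(\ell)^2=\int_0^\ell(2v_\xi^2-\xi U_\xi v^2)\,d\xi=2\Lambda_j-\int_0^\ell(2U+\xi U_\xi)v^2\,d\xi.
\]
The singular part of $U$ cancels in $2U+\xi U_\xi$, so the last integral is $O(1)$. Hence
\begin{equation}\label{eqn:Rellich}
e_j'(0)^2=S_0v_\xi(\ell)^2=\frac{2S_0}{\ell}\Lambda_j+O(1).
\end{equation}
For real $g\in H^1$, an integration by parts gives
\[
\Lambda_j\langle g,e_j\rangle=\int(g'e_j'+\kappa_*^2ge_j)-g(0)e_j'(0).
\]
The functions $\Lambda_j^{-1/2}e_j$ are orthonormal for the inner product defined by this integral. By Bessel's inequality, the integral is $o(\Lambda_j^{1/2})$. The second assertion now follows from \eqref{eqn:Rellich}.\qed

\end{document}
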